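\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{algorithm}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Convergence and Near-Best Accuracy of the AAA Algorithm for Markov Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We analyze the unmodified AAA algorithm for rational approximation on a real interval. The target is an arbitrary non-rational Markov or operator monotone function with singularities off the interval. We prove that the algorithm never produces a spurious pole and converges uniformly. If the sample points resolve the interval, its errors exceed the best errors of the same degrees by only a polynomial factor in the geometric mean, and the whole sequence converges at the optimal exponential rate.
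\end{abstract}

\section{Introduction}\label{sec:intro}

Rational functions approximate functions with nearby singularities far more efficiently than polynomials do. They are therefore used in model reduction, matrix functions and fractional diffusion (see e.g., \cite{BBL,Hof,NST5}). The standard tool for computing them is the AAA algorithm of Nakatsukasa, S\`ete and Trefethen \cite{NST}. It writes the approximant in the barycentric form
\begin{equation}\label{bary}
r_n(z)=\sum_{j=0}^n\frac{w_jf(z_j)}{z-z_j}\bigg/\sum_{j=0}^n\frac{w_j}{z-z_j},
\end{equation}
finds the weights $w_j$ from a linearized least-squares problem on a set of sample points, and places the next support point $z_{n+1}$ where the error is largest.

In practice the result is usually close to the best approximation of the same degree. Explaining this is an open problem; see \cite{NST5} for a survey of the method. To our knowledge, neither convergence nor near-best accuracy has been proved for any infinite-dimensional class of functions. The main obstacle is that the residual being minimized is the error multiplied by the denominator in \eqref{bary}. It does not bound the error, and for general analytic $f$ the approximant may even have poles on the interval \cite{DNT}.

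We solve the problem for the classical model class of rational approximation. Let $I=[-1,1]$, $0<\gamma<1$ and
\begin{equation}\label{class}
f(x)=f(0)+\int_{[-\gamma,\gamma]}\frac{x}{1-\tau x}\dd\nu(\tau),\qquad \kappa:=\frac{1+\gamma}{1-\gamma},
\end{equation}
where $\nu$ is a finite positive measure with infinite support. By Loewner's theorem \cite[Chapter V]{Bha}, these are exactly the non-rational operator monotone functions on $(-1/\gamma,1/\gamma)$. The algorithm is invariant under real affine changes of $x$ and of $f$. Hence \eqref{class} covers all non-rational Markov functions $\int (t-x)^{-1}\dd\tilde\nu(t)$, with $\tilde\nu\geq0$ supported on the real line away from the interval. It also covers $\log x$ and $x^\alpha$, $0<|\alpha|<1$, on $[a,b]\subset(0,\infty)$, with $\kappa=b/a$.

Let $\cR_n$ be the set of real rational functions of type $(n,n)$ without poles in $I$, let $\|\cdot\|$ be the maximum norm on $I$, and put $E_n:=\min_{r\in\cR_n}\|f-r\|>0$. We show that $r_n$ has no spurious poles and converges uniformly to $f$ for any choice of sample points (Theorems \ref{thm:structure} and \ref{thm:plain}). If the $M_n$ sample points used up to step $n$ resolve the interval, then
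\begin{equation}\label{main}
\bigg(\prod_{k=0}^n\frac{\|f-r_k\|}{E_k}\bigg)^{1/(n+1)}\leq 184\,\kappa^2(n+1)^{7/2}M_n^{1/2}
\end{equation}
(Theorem \ref{thm:mean}). Every factor on the left is at least one, and the right side does not depend on $\nu$. For polynomially many samples, the whole sequence has the exponential rate of best approximation (Theorem \ref{thm:all}).

The closest earlier results concern rational interpolants of Markov functions at prescribed nodes \cite{BBL,Gon,GL}. Their optimal rates require nodes computed from the location of the singularities, of which AAA knows nothing. Greedy algorithms that project onto nested linear spaces are well understood \cite{BCDDPW,DPW}, but AAA moves all of its poles at every step.

Our starting point is the analysis by Li, Xu and Zhu \cite{LXZ} of an adaptive finite element method for eigenvalue optimization, which builds on \cite{GP,MSV}. There, too, a nonlinearity prevents the residual from bounding the error. Their argument asks only that the largest indicator be marked. Nestedness and compactness force the marked indicator to vanish, and the marking rule passes this on to all the others. (For the Poisson equation, maximum marking has since been shown to give optimal rates \cite{Li}.) We view AAA as a loop
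\[
\textsf{SOLVE}\to\textsf{ESTIMATE}\to\textsf{MARK}\to\textsf{REFINE}
\]
of the same kind. The nested objects are affine hulls of scaled columns of the Loewner matrix. The key step, Lemma \ref{lem:key}, bounds the nonlinear error at a sample point by the distance from its column to the current hull. It rests on the FKG inequality for a multiple integral related to the Cauchy matrix model \cite{BGS}. The marked distances then multiply to a volume, which we estimate in the manner of \cite{BCDDPW,DPW}. No reverse inequality between distance and error is needed.

Section \ref{sec:alg} states the algorithm, and Section \ref{sec:ex} illustrates the results by three examples. The error bound is derived in Section \ref{sec:bound}. Section \ref{sec:limit} studies the limiting behavior of the approximants and the hulls, and Section \ref{sec:conv} proves the main theorems. We write $f[x,y]$ for a divided difference, with $f[x,x]=f'(x)$. Arithmetic is exact throughout.

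\section{Adaptive algorithm}\label{sec:alg}

\begin{algorithm}[AAA]\label{alg}
Choose $z_0\in I$ and set $S_0=\{z_0\}$. For $n=0,1,\dots$, take a finite sample set $Z_n\subset I\setminus S_n$ with $\#Z_n\geq n+1$ and do the following.
\begin{enumerate}
\item (\textsf{SOLVE}) Find a Euclidean unit vector $w$ minimizing
\begin{equation}\label{ls}
\sum_{x\in Z_n}\Big(\sum_{j=0}^nw_jf[x,z_j]\Big)^2,
\end{equation}
and define $r_n$ by \eqref{bary}.
\item (\textsf{ESTIMATE}) Compute $\eta_n(z):=|f(z)-r_n(z)|$ for $z\in Z_n$, and $\eta_n:=\max_{z\in Z_n}\eta_n(z)$.
\item (\textsf{MARK}) Select $z_{n+1}\in Z_n$ with
\begin{equation}\label{mark}
\eta_n(z_{n+1})=\eta_n.
\end{equation}
\item (\textsf{REFINE}) Set $S_{n+1}=S_n\cup\{z_{n+1}\}$.
\end{enumerate}
\end{algorithm}

The original method \cite{NST} fixes a set $Z$ of $M$ points and takes $Z_n=Z\setminus S_n$ as long as $2n+2\leq M$. The continuum version \cite{DNT} starts from the two endpoints, which corresponds to $z_0=-1$ and $Z_0=\{1\}$. It then samples a few points in each gap between support points. In practice one stops when $\eta_n$ falls below a tolerance.

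We shall use the quantities
\begin{equation}\label{const}
M_n:=\#(Z_0\cup\dots\cup Z_n),\qquad L_n:=23\kappa(n+1)^3,\qquad \Lambda_n:=8\kappa L_n\sqrt{(n+1)M_n}.
\end{equation}
Thus $\Lambda_n$ is the right side of \eqref{main}. We say that the samples \emph{resolve the interval up to step $n$} if
\begin{equation}\label{res}
\operatorname{dist}(x,Z_k\cup S_k)\leq\frac1{2L_k}\qquad\forall x\in I,\quad 0\leq k\leq n.
\end{equation}
For the original method, $M\geq2L_n+1$ equispaced points suffice. This condition serves only to pass from the error on the samples to the error on $I$.

\section{Examples}\label{sec:ex}

The following are consequences of Theorems \ref{thm:structure}, \ref{thm:mean} and \ref{thm:all}. They are not used in the proofs.

\begin{example}[Optimal rate]
Let $f(x)=\int_F(t-x)^{-1}\dd\tilde\nu(t)$, where $F$ is a compact interval disjoint from $I$ and $\tilde\nu'>0$ a.e.\ on $F$. Gonchar \cite{Gon} proved that $E_n^{1/n}\to\exp(-2/\operatorname{cap}(I,F))$, where $\operatorname{cap}$ is the condenser capacity. If \eqref{res} holds for all $n$ and $M_n$ grows polynomially, Theorem \ref{thm:all} gives
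\[
\lim_{n\to\infty}\|f-r_n\|^{1/n}=\exp\big(-2/\operatorname{cap}(I,F)\big).
\]
\end{example}

\begin{example}[Number of steps for arbitrary samples]\label{ex:steps}
Let $F=\{t\in\mathbb R:|t|\geq1/\gamma\}\cup\{\infty\}$. The endpoints of $I$ and $F$ have cross-ratio $\kappa^2$. By the bound on Zolotarev numbers in \cite{BT}, there is $h\in\cR_k$ with
\[
\frac{\|h\|}{\inf_F|h|}\leq4\exp\Big(-\frac{\pi^2k}{\log(16\kappa^2)}\Big).
\]
Inserting the factor $1-h(x)/h(1/\tau)$ under the integral in \eqref{class} produces an element of $\cR_k$. So $E_k$ is at most $\kappa f'(0)$ times the above bound, and Theorem \ref{thm:mean} yields
\[
\min_{k\leq n}\eta_k\leq2\kappa f'(0)\Lambda_n\exp\Big(-\frac{\pi^2n}{4\log(4\kappa)}\Big).
\]
Hence, on any set of $M$ samples, the original method with tolerance $\varepsilon f'(0)$, $\varepsilon<1$, performs at most $O(\log(4\kappa)\log(\kappa M/\varepsilon))$ steps.
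\end{example}

\begin{example}[Root-exponential accuracy]
Fix $0<\alpha<1$. For small $\varepsilon>0$ put $a=\varepsilon^{1/\alpha}$, and apply the original method to $x^\alpha$ with tolerance $\varepsilon$ and $\lceil a^{-2}\rceil$ equispaced samples in $[a,1]$. By Example \ref{ex:steps}, it stops at a degree $n=O(\log^2(1/\varepsilon))$. Condition \eqref{res} holds up to this degree, so the error on $[a,1]$ is at most $2\varepsilon$. On $(0,a)$, Theorem \ref{thm:structure} and \eqref{err} show that $r_n$ is increasing and exceeds $x^\alpha$. Therefore $0<r_n(x)-x^\alpha\leq r_n(a)\leq3\varepsilon$ there. The error on all of $[0,1]$ is thus at most $3e^{-c\sqrt n}$ with $c=c(\alpha)>0$. This is the order of best approximation, up to the value of $c$ \cite{Sta}.
\end{example}

\section{Origin of error bound}\label{sec:bound}

We first express the approximants through positive integrals. Put $\rho_x(\tau):=(1-\tau x)^{-1}$. Then $\rho_0=1$, and for $x\in I$ and $|\tau|\leq\gamma$,
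\begin{equation}\label{rho}
\frac1{1+\gamma}\leq\rho_x(\tau)\leq\frac1{1-\gamma},\qquad|\partial_x\log\rho_x(\tau)|\leq\frac\kappa2.
\end{equation}
Capital letters $A,B,W$ denote formal integer combinations of points, and a finite set is identified with the formal sum of its points. We extend $\rho$ by $\rho_{A\pm B}=\rho_A\rho_B^{\pm1}$. For a tuple $X$ let $V(X):=\prod_{i<j}(x_j-x_i)$ and $\omega_X(z):=\prod_i(z-x_i)$. Define $H_0:=1$ and
\[
H_n(W):=\int_{\tau_1<\dots<\tau_n}V(\tau_1,\dots,\tau_n)^2\prod_{i=1}^n\rho_W(\tau_i)\dd\nu(\tau_i)>0.
\]
Note that $z\mapsto H_n(W-z)$ is a polynomial of degree at most $n$.

By \eqref{class}, $f[x,s]=\int\rho_x\rho_s\dd\nu$. Andr\'eief's identity and Cauchy's determinant formula therefore give, for $n$-tuples $X$ and $S$,
\begin{equation}\label{det}
\det\big(f[x_i,s_j]\big)=V(X)V(S)H_n(X+S).
\end{equation}

\begin{lemma}\label{lem:interp}
Let $S=\{s_0<\dots<s_n\}$ and $X$ be sets of $n+1$ and $n$ points of $I$, not necessarily disjoint. Put $W=S+X$ and $w^X_j:=H_n(W-s_j)/\omega_S'(s_j)$. Then, for $z\in(-1/\gamma,1/\gamma)$,
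\begin{equation}\label{dR}
\sum_{j=0}^n\frac{w_j^X}{z-s_j}=\frac{H_n(W-z)}{\omega_S(z)},\qquad \sum_{j=0}^nw_j^Xf[z,s_j]=\omega_X(z)H_{n+1}(W+z).
\end{equation}
The barycentric function $r$ with support $S$ and weights $w^X$ belongs to $\cR_n$, and
\begin{equation}\label{err}
f(z)-r(z)=\omega_S(z)\,\omega_X(z)\,\frac{H_{n+1}(W+z)}{H_n(W-z)}.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is a partial fraction decomposition. For the second, apply \eqref{det} to the tuples $(X,z)$ and $S$, expand along the last row, and use
\begin{equation}\label{vdm}
V(S)=(-1)^{n-j}\omega_S'(s_j)V(S-s_j).
\end{equation}
The error $f-r$ is the second sum in \eqref{dR} divided by the first.
\end{proof}

For a finite set $Z\subset I$ with at least $n$ points, let
\[
D_n(A,B):=\sum_{X\subset Z,\ \#X=n}V(X)^2H_n(X+A)H_n(X+B)>0.
\]
This is symmetric in $A$ and $B$. By \eqref{det} and the Cauchy--Binet formula, any $n$-tuples $S,S'$ satisfy
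\begin{equation}\label{gram}
\det\Big(\sum_{x\in Z}f[x,s_i]f[x,s_j']\Big)=V(S)V(S')D_n(S,S').
\end{equation}
We can now identify the output of \textsf{SOLVE}. The sign arguments follow the theory of oscillation matrices \cite{GK}, and the link with Gauss quadrature is classical \cite{GL}.

\begin{theorem}\label{thm:structure}
The minimizer of \eqref{ls} is unique up to sign. It is a multiple of the vector $w^Y$ of Lemma \ref{lem:interp}, for $S=S_n$ and some set $Y$ of $n$ points of $I$. Moreover, $r_n$ has the form \eqref{class} with a positive measure $\nu_n$ consisting of $n$ atoms in the convex hull of $\operatorname{supp}\nu$. In particular, its poles are real and lie outside $(-1/\gamma,1/\gamma)$.
\end{theorem}

\begin{proof}
Write $S=S_n=\{s_0<\dots<s_n\}$ and take $Z=Z_n$.

\noindent\textit{Step 1.} The vector $w$ is an eigenvector for the least eigenvalue $\sigma^2$ of the matrix $G_{ij}=\sum_{x\in Z}f[x,s_i]f[x,s_j]$. By \eqref{gram}, $G$ is invertible. Cramer's rule, \eqref{gram} and \eqref{vdm} give
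\begin{equation}\label{inv}
(G^{-1})_{ij}=\frac{K(s_i,s_j)}{\omega_S'(s_i)\omega_S'(s_j)},\qquad K(x,y):=\frac{D_n(S-x,S-y)}{D_{n+1}(S,S)}>0.
\end{equation}
Conjugation by the signs of $\omega_S'(s_j)$ turns $G^{-1}$ into a positive matrix. By Perron's theorem, $\sigma^2$ is simple, and after a change of sign of $w$,
\begin{equation}\label{pos}
a_j:=w_j/\omega_S'(s_j)>0,\qquad0\leq j\leq n.
\end{equation}

\noindent\textit{Step 2.} The residual $R(z):=\sum_jw_jf[z,s_j]$ is analytic near $I$, and it is nonzero because $\sigma>0$. Suppose that the set $X$ of its sign changes in $(-1,1)$ has $m<n$ points. Then $\omega_XR$ does not change sign on $I$. Apply Lemma \ref{lem:interp} to $X$ and a block $S'$ of $m+1$ consecutive points of $S$, and extend the resulting weights by zero to a vector $v$. Then
\[
\sigma^2\,v\cdot w=v\cdot Gw=\sum_{x\in Z}\omega_X(x)R(x)H_{m+1}(S'+X+x).
\]
The right side cannot be positive for one block and negative for another. However, $v$ alternates in sign on $S'$ and is positive at its largest point, and the same holds for $w$ on $S$. So $v\cdot w>0$ for the block ending at $s_n$, and $v\cdot w<0$ for the block ending at $s_{n-1}$. This is a contradiction.

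Hence $R$ vanishes on a set $Y\subset I$ of $n$ points. The matrix $(f[y_i,s_j])$ has rank $n$ by \eqref{det}, and it annihilates both $w$ and $w^Y$. These vectors are therefore proportional.

\noindent\textit{Step 3.} Let $W=S+Y$. Let $t_i$ and $c_i>0$ be the nodes and weights of the $n$-point Gauss rule for the measure $\rho_W\nu$, and let $\nu_n$ have mass $c_i/\rho_W(t_i)$ at $t_i$. The divided difference of $x/(1-\tau x)$ on a sub-multiset $W'$ of $W$ with $j+1\geq2$ points is $\tau^{j-1}\rho_{W'}(\tau)$. This equals $\rho_W$ times a polynomial of degree at most $2n-1$, so it has the same integral against $\nu$ and $\nu_n$. For a suitable constant term, the function \eqref{class} formed with $\nu_n$ thus interpolates $f$ on $W$. By \eqref{err}, so does $r_n$. Two elements of $\cR_n$ that agree at $2n+1$ points, counted with multiplicity, coincide.
\end{proof}

Next we show that the effect on $D_n$ of adding one point hardly depends on whether another has been added. We use the FKG inequality \cite{FKG} in the following form \cite{KR}. Let $p\geq0$ be integrable with respect to a finite product of finite measures on real intervals, and suppose that $p(u\vee v)p(u\wedge v)\geq p(u)p(v)$ for the coordinatewise maximum and minimum. If $\Phi$ and $\Xi$ are bounded and nondecreasing in every variable, then
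\begin{equation}\label{fkg}
\int\Phi\,\Xi\,p\int p\geq\int\Phi\,p\int\Xi\,p.
\end{equation}
The inequality is reversed if exactly one of the two functions is nonincreasing instead.

\begin{lemma}\label{lem:fkg}
Let $\#Z\geq n+1$ and $Q_n(A,B;x):=D_n(A+x,B)/D_n(A,B)$. For all formal combinations $A,B$ of points of $I$ and all $x,y,y'\in I$,
\[
\frac1{1+\gamma}\leq\frac{Q_{n+1}(A+y,B+y';x)}{Q_n(A,B;x)}\leq\frac1{1-\gamma}.
\]
\end{lemma}

\begin{proof}
The number $D_n(A,B)$ is the integral of
\[
p=\prod_{i<j}(\tau_j-\tau_i)_+^2(\xi_j-\xi_i)_+^2(\tau_j'-\tau_i')_+^2\ \prod_{i,j}\frac1{(1-\tau_i\xi_j)(1-\tau_i'\xi_j)}\ \prod_i\rho_A(\tau_i)\rho_B(\tau_i'),
\]
where $1\leq i,j\leq n$. Here $\tau_i$ and $\tau_i'$ are integrated against $\nu$, and $\xi_i$ against the counting measure on $Z$. The two-variable functions $(u-v)_+^2$ and $(1-uv)^{-1}$ satisfy the lattice condition required for \eqref{fkg}. For the first this follows from the log-concavity of $t\mapsto t_+^2$, and for the second from
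\[
(1-uv')(1-u'v)-(1-uv)(1-u'v')=(u'-u)(v'-v).
\]
The condition is preserved under products, so it holds for $p$. We have $Q_n(A,B;x)=\int\Phi p/\int p$ with $\Phi:=\prod_i\rho_x(\tau_i)$. Assume first that $x\geq0$, so that $\Phi$ is nondecreasing.

In the integrand of $D_{n+1}(A+y,B+y')$, denote the last variables of the three groups by $\tau_*,\xi_*,\tau_*'$. This integrand equals $c\,\Xi\,p$, where $c>0$ depends only on the starred variables and
\[
\Xi=\prod_{i=1}^n\frac{(\tau_*-\tau_i)_+^2}{(1-\xi_*\tau_i)(1-y\tau_i)}\cdot\frac{(\xi_*-\xi_i)_+^2}{(1-\tau_*\xi_i)(1-\tau_*'\xi_i)}\cdot\frac{(\tau_*'-\tau_i')_+^2}{(1-\xi_*\tau_i')(1-y'\tau_i')}.
\]
The function $\Xi$ is a product of factors $(a-u)_+/(1-bu)$ with $|ab|<1$. For $u<a$ such a factor has derivative $(ab-1)/(1-bu)^2<0$. Hence $\Xi$ is nonincreasing in the unstarred variables, and \eqref{fkg} gives
\[
\int\Phi\,\Xi\,p\leq Q_n(A,B;x)\int\Xi\,p
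\]
for fixed starred variables. Multiply by $c\rho_x(\tau_*)\leq c/(1-\gamma)$ and integrate over the starred variables. This proves the upper bound.

For the lower bound, single out the first variable of each group instead. The factors of $\Xi$ become $(u-a)_+/(1-bu)$, which are nondecreasing. The last inequality is then reversed, and we use $\rho_x(\tau_*)\geq1/(1+\gamma)$. If $x<0$, then $\Phi$ is nonincreasing, and the first and last variables exchange roles.
\end{proof}

Define $g_n(A;y)>0$ by $g_n(A;y)^2:=D_{n+1}(A+y,A+y)/D_n(A,A)$. By the symmetry of $D_n$,
\[
\frac{g_n(A+x;y)^2}{g_n(A;y)^2}=\frac{Q_{n+1}(A+y,A+y;x)}{Q_n(A,A;x)}\cdot\frac{Q_{n+1}(A+y,A+x+y;x)}{Q_n(A,A+x;x)},
\]
so Lemma \ref{lem:fkg} implies
\begin{equation}\label{g}
\frac1{1+\gamma}\leq\frac{g_n(A+x;y)}{g_n(A;y)}\leq\frac1{1-\gamma}\qquad\forall x,y\in I.
\end{equation}

The function $g_n$ has a geometric meaning. For $s\in I$ let $\psi_s:=(s\,f[x,s])_{x\in Z}\in\mathbb R^Z$. For a set $S=\{s_0,\dots,s_n\}\subset I$ let
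\[
\delta_S(z):=\operatorname{dist}\big(\psi_z,\ \operatorname{aff}\{\psi_s:s\in S\}\big)
\]
be the Euclidean distance to the affine hull. It can only decrease when $S$ grows, and only increase when $Z$ grows. Let $\vol(S)$ be the $n$-dimensional volume of the parallelepiped spanned by $\psi_{s_j}-\psi_{s_0}$, $1\leq j\leq n$, with $\vol(S)=1$ if $n=0$. Since
\[
\psi_s(x)-\psi_{s_0}(x)=(s-s_0)\int\rho_x\rho_s\rho_{s_0}\dd\nu,
\]
formula \eqref{gram} for the measure $\rho_{s_0}\nu$ gives $\vol(S)^2=V(S)^2D_n(S,S)$. Consequently, for $\#Z\geq n+1$ and $z\in I\setminus S$,
\begin{equation}\label{delta}
\delta_S(z)=\frac{\vol(S\cup\{z\})}{\vol(S)}=|\omega_S(z)|\,g_n(S;z).
\end{equation}
The first and last expressions both vanish for $z\in S$.

\begin{lemma}\label{lem:key}
Let $\delta_{S_n}$ be formed with any finite set $Z$ such that $Z_n\subset Z\subset I$. Then
\[
\eta_n(z)\leq2\kappa\,\delta_{S_n}(z)\qquad\forall z\in Z_n.
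\]
\end{lemma}

\begin{proof}
By monotonicity we may take $Z=Z_n$. We keep the notation from the proof of Theorem \ref{thm:structure}.

\noindent\textit{Step 1.} We claim that for $x,y\in I$,
\begin{equation}\label{corr}
K(x,y)^2\leq K(x,x)K(y,y)\leq\kappa^2K(x,y)^2.
\end{equation}
The first inequality is the Cauchy--Schwarz inequality. For the second, put $A=S-x-y$. Then
\[
\frac{K(x,x)K(y,y)}{K(x,y)^2}=\frac{Q_n(A,A+y;y)}{Q_n(A,A+x;y)}\cdot\frac{Q_n(A,A+x;x)}{Q_n(A,A+y;x)}.
\]
Apply Lemma \ref{lem:fkg} with the point $0$ added to the first argument, which changes nothing because $\rho_0=1$. For $u\in I$, it shows that both $Q_n(A,A+x;u)$ and $Q_n(A,A+y;u)$ lie between $1-\gamma$ and $1+\gamma$ times $Q_{n+1}(A,A+x+y;u)$. So each of the two quotients is at most $\kappa$.

\noindent\textit{Step 2.} Let $q(z):=\omega_S(z)\sum_jw_j/(z-s_j)$. This polynomial has degree at most $n$ and satisfies $q(s_i)=w_i\omega_S'(s_i)$. From $w=\sigma^2G^{-1}w$ and \eqref{inv} we obtain
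\[
q(z)=\sigma^2\sum_ja_jK(z,s_j),
\]
first for $z\in S$ and then for all $z$, as the right side also has degree at most $n$. Put $b:=\sum_ja_jK(s_j,s_j)^{1/2}$. By \eqref{pos} and \eqref{corr},
\[
1=\sum_iw_i^2=\sum_ia_iq(s_i)\leq\sigma^2b^2,
\]
and therefore
\[
q(z)\geq\frac{\sigma^2b}{\kappa}K(z,z)^{1/2}\geq\frac\sigma\kappa K(z,z)^{1/2}\qquad\forall z\in I.
\]

\noindent\textit{Step 3.} We have $f-r_n=\omega_SR/q$. For $z\in Z_n$, the identity $\sum_{x\in Z_n}R(x)^2=\sigma^2$ gives $|R(z)|\leq\sigma$. Also $K(z,z)^{-1/2}=g_n(S-z;z)$ by definition. Using \eqref{g} and \eqref{delta}, we conclude that
\[
\eta_n(z)\leq\kappa|\omega_S(z)|\,g_n(S-z;z)\leq\kappa(1+\gamma)|\omega_S(z)|\,g_n(S;z)\leq2\kappa\,\delta_S(z).\qedhere
\]
\end{proof}

\section{Limiting behavior}\label{sec:limit}

Once Theorem \ref{thm:structure} is known, plain convergence follows by a standard argument for rational interpolants.

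\begin{theorem}\label{thm:plain}
There are $c>0$ and $\vartheta\in(0,1)$, depending only on $f$, such that $\|f-r_n\|\leq c\,\vartheta^n$ for every $n$ and every choice of sample sets.
\end{theorem}

\begin{proof}
For $n\geq1$ we have $r_n[z_0,z_1]=f[z_0,z_1]$, so \eqref{rho} gives $\nu_n(\mathbb R)\leq\kappa^2\nu(\mathbb R)$. Moreover $r_n(z_0)=f(z_0)$. Fix $1<\varrho<1/\gamma$. Then $f-r_n$ is analytic and bounded on the disk $|z|\leq\varrho$, uniformly in $n$. It has $2n+1$ zeros in $I$ by \eqref{err}. Divide by the corresponding Blaschke factors $\varrho(z-x)/(\varrho^2-xz)$ and apply the maximum principle. On $I$ each factor is at most $2\varrho/(1+\varrho^2)<1$ in modulus, which proves the claim.
\end{proof}

This argument ignores the module \textsf{MARK}, and its rate is poor when $\kappa$ is large. The effect of marking is seen in the hulls. The vectors $\psi_s$ form a compact curve and the hulls are nested, so the distance from each new vector to the preceding hull must become small. By Lemma \ref{lem:key} and \eqref{mark}, this one distance controls all indicators. This is the counterpart of \cite[Lemma 6.1]{LXZ}. To make it quantitative we need an inverse estimate.

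\begin{lemma}\label{lem:markov}
Let $F=ph$, where $p$ is a polynomial of degree at most $2n+2$ and $h\in C^1(I)$ is positive with $|h'|\leq(n+1)\kappa h$. Then $\|F'\|\leq L_n\|F\|$. In particular, $|F|\geq\frac12\|F\|$ at all points of $I$ within distance $1/(2L_n)$ of a maximum point of $|F|$.
\end{lemma}

\begin{proof}
Put $m=n+1$. Given $z\in I$, choose an interval $J\subset I$ of length $1/(m\kappa)$ containing $z$. On $J$ we have $h\geq h(z)/e$, and hence $|p|\leq e\|F\|/h(z)$. Markov's inequality on $J$ gives $|p'(z)|\leq8m^3\kappa\max_J|p|$. Thus $|F'(z)|\leq(8em^3\kappa+m\kappa)\|F\|\leq L_n\|F\|$.
\end{proof}

By \eqref{rho}, the logarithmic derivatives in $z$ of $H_k(W\pm z)$ and of $g_{k-1}(S;z)$ are bounded on $I$ by $k\kappa/2$. So Lemma \ref{lem:markov} applies to the error \eqref{err} of any interpolant of degree at most $n$. It also applies to $\omega_S\,g_n(S;\cdot)$ when $\#S=n+1$.

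\begin{lemma}\label{lem:vol}
Let $Z=Z_0\cup\dots\cup Z_n$. Every set $S\subset I$ of $n+2$ points satisfies
\[
\vol(S)\leq\Big(\frac{\Lambda_n}{4\kappa}\Big)^{n+1}\prod_{k=0}^nE_k.
\]
\end{lemma}

\begin{proof}
Fix $k\leq n$. Let $r^*$ be the best approximation to $f$ from $\cR_k$, and let $m\leq k$ be its exact degree. By Chebyshev's theorem \cite[Theorem 24.1]{Tre}, $f-r^*$ equioscillates at no fewer than $k+m+2$ points. It therefore has $2m+1$ distinct zeros in $I$. Split them into sets of $m+1$ and $m$ points. The interpolant of Lemma \ref{lem:interp} for these sets agrees with $r^*$ at $2m+1$ points, so it equals $r^*$. Lemma \ref{lem:markov} now gives $\|(f-r^*)'\|\leq L_nE_k$.

Let $\Psi$ be the $M_n\times(n+1)$ matrix with columns $\psi_{s_j}-\psi_{s_0}$, and let $\Psi^*$ be the same matrix with $r^*$ in place of $f$. If $q^*$ is the reduced denominator of $r^*$, then $q^*(x)\,r^*[x,s]$ is a polynomial in $x$ of degree less than $m$. Hence $\operatorname{rank}\Psi^*\leq k$. By the mean value theorem, the entries of $\Psi-\Psi^*$ are at most $2L_nE_k$ in modulus. So the $(k+1)$-st largest singular value of $\Psi$ is at most
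\[
2L_n\sqrt{(n+1)M_n}\,E_k=\frac{\Lambda_n}{4\kappa}E_k.
\]
The product of the $n+1$ singular values of $\Psi$ is $\vol(S)$.
\end{proof}

\section{Convergence}\label{sec:conv}

In this section $n$ is fixed, and $\delta_S$, $g_k$ and $\vol$ are formed with $Z=Z_0\cup\dots\cup Z_n$. Our first main result compares Algorithm \ref{alg} with best approximation degree by degree.

\begin{theorem}\label{thm:mean}
Let $f$ be given by \eqref{class}. For arbitrary sample sets,
\begin{equation}\label{prod}
\prod_{k=0}^n\frac{2\eta_k}{E_k}\leq\Lambda_n^{n+1}.
\end{equation}
If \eqref{res} holds, then $\|f-r_k\|\leq2\eta_k$ for $k\leq n$, and \eqref{main} follows. In that case, for every $\theta\in(0,1)$, the estimate
\[
\|f-r_k\|\leq\Lambda_n^{1/\theta}E_k
\]
holds for all but at most $\theta(n+1)$ of the indices $0\leq k\leq n$.
\end{theorem}

\begin{proof}
By \eqref{mark}, Lemma \ref{lem:key} and \eqref{delta},
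\begin{equation}\label{tele}
\eta_k=\eta_k(z_{k+1})\leq2\kappa\,\delta_{S_k}(z_{k+1})=2\kappa\,\frac{\vol(S_{k+1})}{\vol(S_k)},\qquad0\leq k\leq n.
\end{equation}
The product over $k$ telescopes, and Lemma \ref{lem:vol} gives \eqref{prod}.

By Theorem \ref{thm:structure}, Lemma \ref{lem:markov} applies to $f-r_k$ with the constant $L_k$. Under \eqref{res}, there is thus a point of $Z_k\cup S_k$ at which $|f-r_k|\geq\frac12\|f-r_k\|$. It lies in $Z_k$, since the error vanishes on $S_k$. This proves $\|f-r_k\|\leq2\eta_k$. Finally, all quotients $\|f-r_k\|/E_k$ are at least one and their product is at most $\Lambda_n^{n+1}$. So at most $\theta(n+1)$ of them exceed $\Lambda_n^{1/\theta}$.
\end{proof}

The second main result removes the exceptional indices, at the price of a subexponential factor.

\begin{theorem}\label{thm:all}
Let $f$ be given by \eqref{class} and assume \eqref{res}. Then
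\begin{equation}\label{every}
\|f-r_n\|\leq\Lambda_n^{\ell/2+(n+1)/\ell}\,E_{n+1-\ell}\qquad\text{for all integers }1\leq\ell\leq n+1.
\end{equation}
If \eqref{res} holds for all $n$ and $\log M_n=o(\sqrt n)$, then
\[
\limsup_{n\to\infty}\|f-r_n\|^{1/n}=\limsup_{n\to\infty}E_n^{1/n}.
\]
If moreover $E_n^{1/n}$ converges, then $\|f-r_n\|^{1/n}$ has the same limit.
\end{theorem}

\begin{proof}
Put $\delta^*:=\max_I\delta_{S_n}$ and $p:=n+1-\ell$. By Theorem \ref{thm:mean} and Lemma \ref{lem:key},
\begin{equation}\label{star}
\|f-r_n\|\leq4\kappa\,\delta^*.
\end{equation}
We shall add $\ell$ points to $S_p$ so as to obtain a volume that is large in terms of $\delta^*$.

\noindent\textit{Step 1.} By \eqref{delta} and Lemma \ref{lem:markov}, $\delta_{S_n}\geq\delta^*/2$ on a subinterval of $I$ of length $1/(2L_n)$. In it we choose points $v_0,\dots,v_{\ell-1}$ with mutual distances at least $\beta:=1/(2L_n\ell)$. None of them belongs to $S_n$. Let $U_i:=S_p\cup\{v_0,\dots,v_{i-1}\}$ for $0\leq i\leq\ell$.

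For $i<\ell$, the set $U_i$ arises from $S_{p+i}\subset S_n$ by exchanging $i$ points. By \eqref{g}, each exchange decreases $g_{p+i}(\,\cdot\,;v_i)$ by a factor of at most $\kappa$. Moreover,
\[
|\omega_{U_i}(v_i)|\geq\beta^i|\omega_{S_p}(v_i)|\geq(\beta/2)^i|\omega_{S_{p+i}}(v_i)|.
\]
Hence \eqref{delta} and the nestedness of the hulls imply
\[
\delta_{U_i}(v_i)\geq\Big(\frac\beta{2\kappa}\Big)^i\delta_{S_{p+i}}(v_i)\geq\Big(\frac\beta{2\kappa}\Big)^i\delta_{S_n}(v_i)\geq\Lambda_n^{-i}\,\frac{\delta^*}2.
\]
In the last step we used $2\kappa/\beta=4\kappa L_n\ell\leq\Lambda_n$, which holds because $\ell\leq n+1\leq M_n$.

\noindent\textit{Step 2.} We have $E_k\leq\|f-r_k\|\leq2\eta_k$, so \eqref{tele} gives $\vol(S_p)\geq(4\kappa)^{-p}\prod_{k<p}E_k$. The set $U_\ell$ has $n+2$ points. By Step 1 and Lemma \ref{lem:vol},
\[
\Big(\frac{\delta^*}2\Big)^\ell\Lambda_n^{-\ell(\ell-1)/2}(4\kappa)^{-p}\prod_{k<p}E_k\leq\vol(U_\ell)\leq\Big(\frac{\Lambda_n}{4\kappa}\Big)^{n+1}\prod_{k=0}^nE_k.
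\]
Since $E_k\leq E_p$ for $k\geq p$, it follows that
\[
2\kappa\,\delta^*\leq\Lambda_n^{(\ell-1)/2+(n+1)/\ell}E_p.
\]
Together with \eqref{star} and $2\leq\Lambda_n^{1/2}$, this proves \eqref{every}.

\noindent\textit{Step 3.} Take $\ell=\lceil\sqrt{n+1}\,\rceil$. If $\log M_n=o(\sqrt n)$, then $\log\Lambda_n=o(\sqrt n)$, and the power of $\Lambda_n$ in \eqref{every} is $e^{o(n)}$. Thus
\[
E_n\leq\|f-r_n\|\leq e^{o(n)}E_{n-o(n)},
\]
which gives both statements about $n$-th roots.
\end{proof}

\begin{remark}
The positivity of $\nu$ and the reality of the samples are essential in Theorem \ref{thm:structure} and Lemma \ref{lem:fkg}. Our results therefore say nothing about general analytic functions or complex sample sets. For these it remains open whether a subsequence of AAA approximants must converge uniformly. We also do not know whether, within the class \eqref{class}, the quotient $\|f-r_n\|/E_n$ is polynomially bounded at every single step.
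\end{remark}

\end{document}
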